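\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\title{\textbf{Automata and free actions on products\\ of two locally finite trees}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\VH}{\mathcal{VH}}
\newcommand{\Gr}{\mathcal{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rt}{\varnothing}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{question}{Question}
\newtheorem{remark}{Remark}

\begin{document}

\maketitle

\begin{abstract}
Fisher, Larsen, Spatzier and Stover asked whether the fundamental group of a closed surface of genus at least two acts freely on a finite product of trees of bounded valence. We prove that it does, and that two trees are enough. More generally, the fundamental group of every compact non-positively curved $\VH$ square complex acts freely on a product of two locally finite regular trees, with an orbit map whose bi-Lipschitz constant is arbitrarily close to $1$. It follows that every finitely presented group with a free factor-preserving action on a product of two simplicial trees has such an action on a product of two locally finite trees.

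The proof uses the correspondence between square complexes and automata. A $\VH$ complex with one vertex is a partial automaton. We complete it to an infinite automaton over a finite alphabet, and we choose the missing transitions level by level so that few horizontal letters can cancel.

\vspace{0.2cm}\textit{2020 Mathematics Subject Classification}: 20F65, 20E08, 20F67, 20M35
\end{abstract}

\section{Introduction}

Since the work of Wise \cite{Wise:PhD,Wise:CSC} and of Burger and Mozes \cite{BM}, cocompact lattices in products of two locally finite trees have been a standard source of groups with unexpected properties. Much less is known about groups that act freely, but not cocompactly, on such a product. The basic test case is the fundamental group of a closed orientable surface of genus $g\geq 2$. A filling pair of multicurves gives a free action of this group on a product of two trees, but the vertices of these trees have infinite valence. Fisher, Larsen, Spatzier and Stover \cite{FLSS} asked whether the group acts freely on a finite product of trees of \emph{bounded} valence.

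They found restrictions on such an action, and showed that a faithful representation in $\mathrm{PGL}_2$ over a global function field would produce one. Button \cite{Button} gave further evidence for a positive answer. He also showed that local finiteness can be a real obstruction: there is a virtually special group with a proper factor-preserving action on a finite product of trees, but with none on a finite product of locally finite trees. If equivariance is dropped, the answer is known. By a theorem of Buyalo, Dranishnikov and Schroeder \cite{BDS}, the hyperbolic plane embeds quasi-isometrically in a product of two binary trees. As far as we know, the equivariant question has remained open for every number of factors.

We answer it as a special case of a theorem on square complexes. Throughout the paper, $d$ is the edge-path metric on the vertices of a complex.

{
\renewcommand{\thetheorem}{\ref{thm_main}}
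\begin{theorem}
Let $\Delta$ be a compact connected non-positively curved $\VH$ complex and let $\varepsilon>0$. There exist locally finite regular trees $T$, $T'$, a free factor-preserving action of $\pi_1(\Delta)$ on $T\times T'$, and an equivariant map $F$ from the vertices of $\widetilde{\Delta}$ to the vertices of $T\times T'$ such that
\[
(1-\varepsilon)\,d(u,v)\leq d(F(u),F(v))\leq d(u,v)\qquad\mbox{for all $u,v$.}
\]
\end{theorem}
\addtocounter{theorem}{-1}
}

{
\renewcommand{\thetheorem}{\ref{cor_surface}}
\begin{corollary}
The fundamental group of a closed orientable surface of genus $g\geq 2$ acts freely on a product of two locally finite regular trees, and the orbit maps are quasi-isometric embeddings.
\end{corollary}
\addtocounter{theorem}{-1}
}

The number of factors is optimal, because a group acting freely on one tree is free. Theorem~\ref{thm_main} assumes neither hyperbolicity nor residual finiteness. It applies, for instance, to right-angled Artin groups defined by bipartite graphs, and it shows that for free actions on two trees Button's phenomenon does not occur.

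{
\renewcommand{\thetheorem}{\ref{cor_fp}}
\begin{corollary}
Let $G$ be a finitely presented group with a free factor-preserving action on a product of two simplicial trees. Then $G$ has a free factor-preserving action on a product of two locally finite regular trees whose orbit maps are quasi-isometric embeddings.
\end{corollary}
\addtocounter{theorem}{-1}
}

Our starting point is the method of Bondarenko and Kivva \cite{BK}, which is built on the correspondence of Glasner and Mozes \cite{GM} (see \cite{CV} for another recent use of it). The vertical edges of a complete $\VH$ complex with one vertex are the states of an automaton, the horizontal edges are its letters, and properties of the fundamental group can be read from the action of the states on words. In \cite{BK} this action is given. Suitable powers of words in the states fix long words in the letters, and the resulting relations force the failure of separability and of residual finiteness.

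We apply the same correspondence to complexes that are not complete, so that most of the action is ours to choose. Completing such a complex by finitely many squares, as in \cite{Wise:PhD}, adds relations to the group. Instead we enlarge the alphabet once, and send every missing transition to a new state. This gives an action of the original group on a locally finite tree $T$. Powers still fix long words, so horizontal letters that do not cancel in the group will sometimes cancel in $T$. We show that the transitions can be chosen so that each cancellation is paid for by many vertical letters. The dual automaton gives a second tree with the roles of the two directions exchanged, and no element can lose much length in both.

The difficulty is that cancellations are nested, and a small loss at each of infinitely many scales would be fatal. We therefore measure paths by a weight in which horizontal edges count negatively, and prove by one induction that the relevant paths have large weight and that there are few paths of small weight. Two familiar ideas enter here. The count is a weighted form of the argument that large girth keeps a random walk from concentrating (see \cite{BG}). The transitions are chosen by the method of conditional expectations (see \cite{AS}).

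Section~\ref{sect_complexes} associates a partial automaton to a $\VH$ complex. Section~\ref{sect_completions} defines its completions and their actions on trees. A suitable completion is constructed in Section~\ref{sect_choice}, and the results stated above are deduced in Section~\ref{sect_products}.

\section{Square complexes and partial automata}\label{sect_complexes}

\subsection{$\VH$ complexes}

A \textit{$\VH$ complex} is a square complex whose edges are divided into vertical and horizontal ones in such a way that the two kinds alternate around each square. Its vertex links are bipartite graphs. The complex is \textit{non-positively curved} if no link has a double edge, and \textit{complete} if all links are complete bipartite graphs. The universal cover of a connected non-positively curved complex is CAT(0); hence the complex is aspherical and its fundamental group is torsion-free (see \cite{BH}).

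Until Section~\ref{sect_products}, $\Delta$ is a compact non-positively curved $\VH$ complex with one vertex and at least one edge of each kind, and $G=\pi_1(\Delta)$. Let $S$ and $X$ be the sets of oriented vertical and horizontal edges. Thus $S=S^{-1}$, $X=X^{-1}$, and $N=\#S+\#X\geq 4$. We fix a subset $S^{+}\subset S$ containing one orientation of each vertical edge.

The vertices of $\widetilde{\Delta}$ are identified with the elements of $G$. Each hyperplane of $\widetilde{\Delta}$ is dual to edges of one kind only. An edge path crosses every hyperplane that separates its endpoints, and a shortest path crosses only these, once each \cite{Sageev}. Therefore the word length of $g\in G$ splits as
\[
|g|=|g|_S+|g|_X,
\]
where every word representing $g$ has at least $|g|_S$ letters from $S$ and at least $|g|_X$ letters from $X$, and a shortest word attains both bounds.

\subsection{The partial automaton of a complex}

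Following \cite{GM,BK}, we regard $S$ as a set of states and $X$ as an alphabet. We draw an arrow $s\xrightarrow{x|y}t$ whenever the boundary of a square can be read as $sxt^{-1}y^{-1}$, with $s,t\in S$ and $x,y\in X$. The four corners of the square give the arrows
\begin{equation}\label{eqn_arrows}
s\xrightarrow{x|y}t,\qquad s^{-1}\xrightarrow{y|x}t^{-1},\qquad t\xrightarrow{x^{-1}|y^{-1}}s,\qquad t^{-1}\xrightarrow{y^{-1}|x^{-1}}s^{-1}.
\end{equation}
The group $G$ is presented by the generators $S\cup X$, with their formal inverses, and the relations $sx=yt$.

Since the link has no double edges, for each pair $(s,x)$ there is at most one arrow from $s$ with input $x$. We call this partial automaton $A$. The complex is complete exactly when every pair has an arrow.

\begin{example}\label{ex_genus2}
The arrows
\[
s_1\xrightarrow{x_3|x_1}s_2,\qquad s_2\xrightarrow{x_2|x_2}s_1,\qquad s_3\xrightarrow{x_1|x_3}s_3
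\]
describe the translation surface glued from three squares arranged in the shape of the letter L. It has one vertex, whose link is a cycle of length $12$, and its Euler characteristic is $1-6+3=-2$. So it is a non-positively curved $\VH$ structure on the closed orientable surface of genus two. Only $12$ of the $36$ pairs $(s,x)$ have an arrow.
\end{example}

\section{Completions and actions on trees}\label{sect_completions}

\subsection{The action defined by a completion}

Let $Y\supset X$ be a finite set with $q+1$ elements. Let $\sigma_s$, $s\in S$, be permutations of $Y$ such that $\sigma_{s^{-1}}=\sigma_s^{-1}$ and $\sigma_s(x)=y$ for every arrow $s\xrightarrow{x|y}t$. A letter $z\in Y$ is \textit{free for $s$} if there is no arrow from $s$ with input $z$. By (\ref{eqn_arrows}), $\sigma_s$ maps the letters free for $s$ onto the letters free for $s^{-1}$.

Let $T$ be the tree whose vertices are the empty word $\rt$ and the words $za_2\ldots a_r$ with $z\in Y$ and $a_i\in\Z/q$. Each nonempty word is joined to the word obtained by deleting its last letter. The tree is regular of degree $q+1$. The length $|w|$ of a word is called its \textit{level}.

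\begin{definition}
A \textit{completion} of $A$ consists of $Y$, the permutations $\sigma_s$, and an element $\xi(s,u)\in\Z/q$ for each $s\in S^{+}$ and each nonempty word $u$ whose first letter is free for $s$.
\end{definition}

We let the generators of $G$ act on $T$. For each $x\in X$ fix a bijection $c_x:Y\setminus\{x^{-1}\}\rightarrow\Z/q$, and put
\[
x(\rt)=x,\qquad x(zw)=x\,c_x(z)\,w\quad\mbox{for $z\in Y\setminus\{x^{-1}\}$.}
\]
This maps the words that do not begin with $x^{-1}$ bijectively onto the words that begin with $x$, and raises the level by one. On the words that begin with $x^{-1}$, we define $x$ to be the inverse of the corresponding map for $x^{-1}$. The result is an automorphism of $T$ with inverse $x^{-1}$.

Every $s\in S$ fixes $\rt$. For $s\in S^{+}$, on the words whose first letter $z$ is free for $s$ we put
\begin{equation}\label{eqn_free}
s(z)=\sigma_s(z),\qquad s(ua)=s(u)\,(a+\xi(s,u)).
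\end{equation}
This is a bijection onto the words whose first letter is free for $s^{-1}$, and on those words we define $s^{-1}$ as its inverse. Then (\ref{eqn_free}) holds for all $s\in S$ with the convention $\xi(s^{-1},s(u))=-\xi(s,u)$. On the remaining words the action is dictated by $A$:
\begin{equation}\label{eqn_forced}
s(w)=y\,t\,x^{-1}(w)\qquad\mbox{if $w$ begins with $x$ and $s\xrightarrow{x|y}t$.}
\end{equation}
Here $x^{-1}(w)$ has smaller level than $w$, so this is a definition by induction on the level. In the language of automata, the transducer follows $A$ as long as $A$ has an arrow, and then passes to new states whose outputs are recorded by $\xi$.

\begin{lemma}\label{lemma_action}
These maps define an action of $G$ on $T$ by automorphisms.
\end{lemma}
\begin{proof}
We check by induction on the level of $w$ that every $s\in S$ preserves this level, changes the first letter by $\sigma_s$, commutes with deletion of the last letter, and satisfies $s^{-1}s(w)=w$. This is clear in case (\ref{eqn_free}). In case (\ref{eqn_forced}), the word $w'=x^{-1}(w)$ does not begin with $x^{-1}$. Since $\sigma_t(x^{-1})=y^{-1}$ by (\ref{eqn_arrows}), the word $t(w')$ does not begin with $y^{-1}$. Hence $s(w)=yt(w')$ has the same level as $w$ and begins with $y$. Compatibility with deletion is inherited from $x^{-1}$, $t$ and $y$. The second arrow in (\ref{eqn_arrows}) gives $s^{-1}s(w)=xt^{-1}y^{-1}yt(w')=w$. So every $s$ is an automorphism of $T$.

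It remains to check that $sx(w)=yt(w)$ for each arrow $s\xrightarrow{x|y}t$. If $w$ does not begin with $x^{-1}$, this is (\ref{eqn_forced}) applied to $x(w)$. If $w$ begins with $x^{-1}$, then the third arrow in (\ref{eqn_arrows}) gives $t(w)=y^{-1}sx(w)$.
\end{proof}

\subsection{The graph of free transitions}

Let $\Gr$ be the Schreier graph of this action, with the transitions (\ref{eqn_forced}) removed. Its vertices are the vertices of $T$. From a word $w$ there is a \textit{horizontal} edge $(x,w)$ to $x(w)$ for every $x\in X$. There is a \textit{vertical} edge $(s,w)$ to $s(w)$ for every $s\in S$ such that $w=\rt$ or the first letter of $w$ is free for $s$. The inverse of the edge $(z,w)$ is $(z^{-1},z(w))$.

Vertical edges preserve the level. A horizontal edge is \textit{ascending} or \textit{descending}: it changes the level by $+1$ or $-1$. We view $\xi$ as a function on the vertical edges of positive level. The part of $\Gr$ up to level $j$ depends only on the values of $\xi$ at levels below $j$.

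A path in $\Gr$ is determined by its initial vertex and its label, the sequence $z_1\ldots z_n$ of generators in the order in which they are applied. The path is \textit{reduced} if its label is freely reduced. A \textit{cycle} is a nonempty closed path with cyclically reduced label; it may pass through a vertex several times. Every nonempty reduced closed path has a subpath that is a cycle. The \textit{signed label} of a path records in addition the sign $+1$ or $-1$ of each horizontal edge.

If all vertices of a path have level at least $i$, then deleting the last $i$ letters of each vertex gives a path in $\Gr$ with the same signed label. This is immediate from the formulas above. We call it a \textit{truncation} of the path. A truncation of a cycle is a cycle.

Let $|p|_S$ and $|p|_X$ be the numbers of vertical and horizontal edges of a path $p$.

\begin{lemma}\label{lemma_path}
For every $g\in G$ there is a reduced path $p$ in $\Gr$ from $\rt$ to $g(\rt)$ with $|p|_S\leq|g|_S$ and $|p|_X\geq|g|_X$.
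\end{lemma}
\begin{proof}
Apply the letters of a shortest word for $g$ to $\rt$, one after another. If a step is of type (\ref{eqn_forced}), replace it by the three steps $x^{-1},t,y$. The new vertical step is made at a lower level, so the process ends with a path in $\Gr$. The number of vertical steps has not changed. Now cancel backtracks. The label $z_1\ldots z_n$ of the resulting path satisfies $z_n\cdots z_1=g$, so it has at least $|g|_X$ horizontal letters.
\end{proof}

\subsection{Excursions}

\begin{definition}
An \textit{excursion} is a reduced path with at least two edges whose endpoints have the same level $r$ and whose other vertices have levels greater than $r$. Its \textit{height} is its highest level minus $r$.
\end{definition}

Every excursion truncates to an excursion from $\rt$ of the same height. By taking maximal excursions we obtain the \textit{standard decomposition} of a reduced path with levels in $[0,H]$. It presents the path as a concatenation of vertical edges, excursions, at most $H$ further descending edges, and at most $H$ further ascending edges. If the path starts at $\rt$, then there are no further descending edges, and the number of further ascending edges is the level of the endpoint.

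A \textit{peak} of a reduced path is a subpath formed by an ascending edge, a vertical path, and a descending edge. An ascending edge labeled $x$ ends at a word beginning with $x$, and the only descending edge from such a word is labeled $x^{-1}$. Hence the vertical part of a peak is nonempty, and both of its endpoints begin with a letter of $X$.

\section{The choice of a completion}\label{sect_choice}

Fix an integer $m\geq 1$ and put $K=100m$. The \textit{weight} of a path, or of a word in the generators, is
\[
\ell(p)=|p|_S-m\,|p|_X.
\]
It is additive, and it is not changed by inversion or truncation. The goal of this section is the following statement.

\begin{theorem}\label{thm_completion}
There is a completion of $A$ with the following properties.
\begin{enumerate}
\item[\textup{(E)}] Every excursion of height $e$ has weight at least $Ke$.
\item[\textup{(C)}] Every cycle with lowest level $r\geq 1$ has weight at least $3Kr$.
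\end{enumerate}
\end{theorem}

Only (E) is used in Section~\ref{sect_products}, but (C) is needed for the induction. We say that (E) and (C) hold \textit{up to level $j$} if they hold for the excursions from $\rt$ and the cycles that have no vertex above level $j$. By truncation, (E) then holds for all excursions of height at most $j$.

Put $j_0=300$ and $j_{k+1}=\lceil 1.02\,j_k\rceil$. Then $j_{k+2}\leq 1.05\,j_k$ for all $k$.

\subsection{The first level}

\begin{lemma}\label{lemma_first}
One can choose $Y$ and the permutations $\sigma_s$ so that $q>(4N)^{250K}$ and, for every $\xi$, properties \textup{(E)} and \textup{(C)} hold up to level $j_1$.
\end{lemma}
\begin{proof}
Let $L=\max\{4Kj_1,(4N)^{250K}\}$. Free groups are residually finite, so the free group on $S^{+}$ has a finite quotient $Q$ in which no nonempty reduced word of length at most $2L$ is trivial. Put $Y=X\times Q$, and identify $x\in X$ with $(x,1)$. Then $q>L$.

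For $s\in S^{+}$, start with the permutation $(x,b)\mapsto(x,sb)$ of $Y$. For each arrow $s\xrightarrow{x|y}t$, exchange the images of $(x,1)$ and $(y,s^{-1})$, so that
\[
\sigma_s(x,1)=(y,1),\qquad \sigma_s(y,s^{-1})=(x,s).
\]
Different arrows from $s$ have different inputs and, by (\ref{eqn_arrows}), different outputs. So the exchanges involve disjoint pairs, and $\sigma_s$ is a permutation of the required form.

The transitions $(x,1)\mapsto(y,1)$ are not edges of $\Gr$. Therefore an edge of $\Gr$ at level one with label $s\in S$ multiplies the second coordinate by $s$ or by $s^2$. Consider a nonempty reduced vertical path at level one, with $n$ edges, which is closed or joins two letters of $X$. Its endpoints have the same second coordinate, so it gives a nonempty reduced word of length at most $2n$ that is trivial in $Q$. Hence $n>L$. By truncation, the vertical part of every peak has more than $L$ edges, and so does every vertical cycle at a positive level.

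Vertical cycles of level between $1$ and $j_1$ thus satisfy (C). Any other cycle or excursion $p$ with horizontal edges and with levels in $[0,j_1]$ has $P\geq 1$ peaks, counted cyclically if $p$ is a cycle. Then $|p|_S\geq LP$ and $|p|_X\leq 2j_1P$. So $\ell(p)\geq L-2mj_1\geq 3Kj_1$.
\end{proof}

From now on $Y$ and the permutations $\sigma_s$ are fixed as in Lemma~\ref{lemma_first}.

\subsection{Counting words of small weight}

A \textit{$j$-block} is either a letter of $S$ or the signed label of an excursion from $\rt$ of height at most $j$. Let $\mathcal{W}_j$ be the set of signed words of weight less than $4Kj$ that are concatenations of $j$-blocks and at most $3j$ further signed letters of $X$. This set depends only on the part of $\Gr$ up to level $j$.

\begin{lemma}\label{lemma_count}
If \textup{(E)} holds up to level $j$, then $\#\mathcal{W}_j\leq(4N)^{5Kj}$.
\end{lemma}
\begin{proof}
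Put $\theta=1/(4N)$. Let $Z_n$ be the sum of $\theta^{\ell(p)}$ over the excursions $p$ from $\rt$ with height at most $j$ and at most $n$ edges. We first prove that $Z_n\leq 1/4$ for all $n$. We have $Z_0=0$; assume that $Z_n\leq 1/4$.

For a path $p$ from level $r$ to level $r'$, put $\ell^{*}(p)=\ell(p)+(m+1)(r'-r)$. The function $\ell^{*}$ is additive. It equals $1$ on vertical and ascending edges, is negative on descending edges, and agrees with $\ell$ on excursions. By the standard decomposition,
\begin{equation}\label{eqn_prefixes}
\sum_{p'}\theta^{\ell^{*}(p')}\leq\sum_{i\geq 0}(N\theta+Z_n)^i\leq 2,
\end{equation}
where $p'$ runs over the reduced paths from $\rt$ with at most $n$ edges and with levels in $[0,j]$.

Let $p$ be an excursion counted in $Z_{n+1}$. Write $p=p'\tau$, where $\tau$ is the shortest terminal segment with $\ell^{*}(\tau)\geq 1$. It exists because $\ell^{*}(p)\geq K$. An edge adds at most $1$ to $\ell^{*}$, so $\ell^{*}(\tau)=1$. In particular $p'$ is nonempty, and every terminal segment of $\tau$ has $\ell^{*}\leq 1$.

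We claim that $\tau$ is determined by its initial vertex. Suppose that two different such segments start at the same vertex. Each of them reaches $\rt$ only at its end, so neither is an initial segment of the other. After removing their common initial part, we get nonempty paths $\tau_1,\tau_2$ from a vertex of some level $r\geq 1$ to $\rt$, with different first edges. Then $\tau_1^{-1}\tau_2$ is an excursion of height between $r$ and $j$, and
\[
\ell(\tau_1^{-1}\tau_2)=\ell^{*}(\tau_1)+\ell^{*}(\tau_2)+2(m+1)r\leq(2m+4)r<Kr.
\]
This contradicts (E) and proves the claim. So $p$ is determined by $p'$, and (\ref{eqn_prefixes}) gives $Z_{n+1}\leq 2\theta\leq 1/4$.

It follows that the sum of $\theta^{\ell}$ over all $j$-blocks is at most $1/2$, and the sum over all finite sequences of $j$-blocks is at most $2$. A word of $\mathcal{W}_j$ consists of $i\leq 3j$ signed letters and $i+1$ such sequences, and the total weight of the sequences is less than $4Kj+3mj$. Therefore
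\[
\#\mathcal{W}_j\leq\theta^{-4Kj-3mj}\sum_{i=0}^{3j}(2N)^i\,2^{i+1}\leq 4\,(4N)^{(4K+3m+3)j}\leq(4N)^{5Kj}.\qedhere
\]
\end{proof}

\subsection{Paths of small weight}

The next lemma shows that a violation of (E) or (C) slightly above level $j$ can be recognized at level $j$, where it never repeats a highest edge.

\begin{lemma}\label{lemma_structure}
Let a completion satisfy \textup{(E)} and \textup{(C)} up to level $j$, and let $j\leq H\leq 1.05j$. Let $p$ be either an excursion from $\rt$ violating \textup{(E)} or a cycle violating \textup{(C)}, with highest level $H$.
\begin{enumerate}
\item If $p$ is a cycle, then it lies above level $H-j$. If $p$ is an excursion, then it lies above level $H-j$ between any two of its vertices of level $H$.
\item The path $p$ traverses at least one vertical edge of level $H$. Different traversals of such edges have different truncations to level $j$, even as unoriented edges.
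\item The cyclic permutation of the signed label of $p$ that begins with any one of these traversals belongs to $\mathcal{W}_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
We begin with two estimates. An excursion of height $e>j$ consists of an ascending edge, a concatenation of vertical edges and lower excursions, and a descending edge. One of the lower excursions has height $e-1$. By induction on $e$, for $j\leq e\leq H$ the weight is at least $Kj-2m(e-j)\geq Kj-0.1mj$. Hence
\begin{equation}\label{eqn_weakE}
\mbox{every excursion of height $e\leq H$ has weight at least $0.9Ke$.}
\end{equation}
By the standard decomposition, every reduced path with levels in $[0,H]$ now has weight at least $-2mH=-0.02KH$. So, for a subpath $p_1$ of $p$, and for two non-overlapping subpaths $p_1,p_2$, we have
\begin{equation}\label{eqn_subpaths}
\ell(p)\geq\ell(p_1)-0.04KH,\qquad \ell(p)\geq\ell(p_1)+\ell(p_2)-0.06KH.
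\end{equation}
If $p$ is a cycle, we may rotate it before applying (\ref{eqn_subpaths}).

A vertical edge of level $H$ exists because $p$ either is a vertical cycle or has a peak at level $H$. Note also that $\ell(p)<3KH<4Kj$ and $H-j\leq 0.05H$.

\emph{The case of a cycle.} Let $r$ be the lowest level, so that $\ell(p)<3Kr$. Starting from a lowest vertex, $p$ is a concatenation of vertical edges and excursions, one of which has height $H-r$ if $H>r$. By (\ref{eqn_weakE}), $0.9K(H-r)<3Kr$, that is, $H<13r/3$. It follows that $r-(H-j)>0.78r$, which proves item~1. Thus $p$ truncates to a cycle $\bar{p}$ with levels in $(0.78r,j]$.

Suppose that $\bar{p}$ traverses an edge $f$ twice. Up to rotation, $\bar{p}=f\alpha f\beta$ or $\bar{p}=f\alpha f^{-1}\beta$. In the first case $f\alpha$ and $f\beta$, and in the second case $\alpha$ and $\beta$, are nonempty reduced closed paths. Each of them contains a cycle, whose weight is at least $3K\cdot 0.78r$ by (C). Then (\ref{eqn_subpaths}) gives
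\[
\ell(p)\geq 4.68Kr-0.06KH>3Kr,
\]
a contradiction. This proves item~2. For item~3, take the standard decomposition of the rotated cycle. Its excursions have height at most $H-r<j$, and there are at most $2H\leq 3j$ further horizontal edges.

\emph{The case of an excursion.} Now $\ell(p)<KH$. The path $p$ cannot contain two non-overlapping excursions of height at least $0.6H$, because (\ref{eqn_weakE}) and (\ref{eqn_subpaths}) would give $\ell(p)\geq(1.08-0.06)KH$. Hence $p$ lies above level $0.4H$ between any two of its vertices of level $H$. This proves item~1.

Suppose that two traversals at level $H$ truncate to the same unoriented edge of level $j$. The segment of $p$ that starts with the first and ends with the second truncates to a reduced path with levels in $(0.35H,j]$. This path contains a nonempty closed subpath, and therefore a cycle. By (C) and (\ref{eqn_subpaths}), $\ell(p)\geq(1.05-0.04)KH$. This contradiction proves item~2.

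For item~3, write $p=p_1fp_2$ with $f$ a vertical edge of level $H$, and take the standard decompositions of $fp_2$ and $p_1$. Together they have $2H\leq 3j$ further horizontal edges. Suppose that one of their excursions has height at least $0.6H$. It starts at a level $r'\leq 0.4H$, and it does not overlap the excursion from level $r'$ that contains $f$. We have seen that this is impossible. So all these excursions have height less than $0.6H<j$.
\end{proof}

\subsection{The inductive step}

\begin{lemma}\label{lemma_step}
Let $j=j_k$ and $j'=j_{k+1}$. Suppose that $\xi$ is chosen at the levels below $j$, and that \textup{(E)} and \textup{(C)} hold up to level $j$. Then $\xi$ can be chosen at the levels $j,\ldots,j'-1$ so that, whatever its values at higher levels, no excursion from $\rt$ and no cycle with highest level in $[j',1.05j]$ violates \textup{(E)} or \textup{(C)}.
\end{lemma}
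\begin{proof}
\emph{Patterns.} A \textit{pattern} is a word $W\in\mathcal{W}_j$ such that its first letter is in $S^{+}$, the sum of its signs is zero, and all partial sums of the signs are non-positive. We view $W$ as a cyclic word with a distinguished first letter. A \textit{top letter} is a vertical letter that is read when the partial sum is zero. Let $-\mu$ be the least partial sum. The pattern is \textit{shallow} if $\mu<j$ and \textit{deep} if $\mu\geq j'$. We ignore all other patterns.

Let $j\leq i\leq j'$. An \textit{$i$-realization} of a shallow pattern $W$ is a closed path with signed label $W$ that starts at level $i$. For a deep pattern $W$, let $W_i$ be the shortest subword of the cyclic word $W$ that contains the first letter and that begins and ends where the partial sum is $-i$. An \textit{$i$-realization} of $W$ is a closed path at $\rt$ with signed label $W_i$.

In both cases the highest level is $i$, and the vertical edges of level $i$ correspond to top letters. The edge corresponding to the first letter of $W$ is the \textit{leading edge}. A realization is determined by its pattern and its leading edge. Every $(i+1)$-realization gives an $i$-realization by truncation, after passing to a subpath in the deep case. We say that the former \textit{extends} the latter.

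Fix a linear order on the unoriented vertical edges of level $j$. Call a $j$-realization of $W$ \textit{admissible} if it contains all top letters of $W$, and the edges of the top letters other than the first are strictly smaller than the leading edge. Call an $i$-realization admissible if it gives an admissible $j$-realization. For an edge $f$ of level $i$ with label in $S^{+}$, let $n_i(f)$ be the number of patterns that have an admissible $i$-realization with leading edge $f$. We shall choose $\xi$ so that
\begin{equation}\label{eqn_decay}
n_i(f)\leq q^{-(i-j)}\,\#\mathcal{W}_j\qquad\mbox{for all $f$ and all $j\leq i\leq j'$.}
\end{equation}
For $i=j$ this is obvious.

\emph{The choice of $\xi$.} Suppose that $\xi$ is chosen below level $i$, where $j\leq i<j'$, and that (\ref{eqn_decay}) holds for $i$. Go through the edges $f$ of level $i$ with labels in $S^{+}$, in increasing order of their truncations to level $j$, breaking ties arbitrarily.

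Let $\rho$ be an admissible $i$-realization with leading edge $f$. Then $\rho$ traverses $f$ exactly once. When we come to $f$, the values of $\xi$ on all other vertical edges of $\rho$ of level $i$ have already been chosen. An extension of $\rho$ has no vertical edges of level $i+1$ except those lying over edges of $\rho$, because $\rho$ contains all top letters. So the existence of an extension depends only on $\xi(f)$ and on earlier choices. We claim that an extension exists for at most one value of $\xi(f)$.

Suppose that the pattern is shallow. Then all vertices of an extension have level at least $2$, so its horizontal edges do not change the last letter. By (\ref{eqn_free}), a vertical edge lying over an edge $f'$ of $\rho$ adds $\xi(f')$ to the last letter. The extension is closed, so the sum of $\xi$ over the vertical edges of $\rho$ is zero. This equation determines $\xi(f)$.

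Suppose that the pattern is deep. The part of an extension before its leading edge starts at $\rt$, has a prescribed label, and uses no edge lying over $f$. Hence it does not depend on $\xi(f)$. The same is true of the part after the leading edge, read backwards from $\rt$. So both endpoints of the leading edge are determined, and $\xi(f)$ must be the difference of their last letters. The claim is proved.

Each of the $n_i(f)$ realizations thus singles out at most one of the $q$ possible values of $\xi(f)$. Choose a value that is singled out at most $n_i(f)/q$ times. Then $n_{i+1}(\tilde{f})\leq n_i(f)/q$ for every edge $\tilde{f}$ of level $i+1$ lying over $f$. This gives (\ref{eqn_decay}) for $i+1$.

\emph{Conclusion.} We have $j'-j\geq j/50$ and $q>(4N)^{250K}$. By Lemma~\ref{lemma_count} and (\ref{eqn_decay}), $n_{j'}(f)<1$ for every $f$. So there are no admissible $j'$-realizations.

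Extend $\xi$ arbitrarily, and suppose that $p$ is a violating excursion from $\rt$ or a violating cycle, with highest level $H\in[j',1.05j]$. By item~2 of Lemma~\ref{lemma_structure}, exactly one traversal of a vertical edge of level $H$ has the largest truncation to level $j$. Inverting $p$ if necessary, we may assume that its label is in $S^{+}$. By item~3, the signed label of $p$, read cyclically from this traversal, is a pattern $W$. If $p$ is a cycle, then $W$ is shallow by item~1. If $p$ is an excursion, then $\mu=H\geq j'$, so $W$ is deep, and $W_j$ contains all top letters by item~1. Delete the last $H-j'$ letters of the vertices of $p$, after passing to the subpath labeled $W_{j'}$ in the deep case. The result is an admissible $j'$-realization of $W$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_completion}]
We choose $\xi$ at the levels below $j_k$, by induction on $k$, so that for every choice of the remaining values (E) and (C) hold up to level $j_{k+1}-1$. For $k=0$ any choice works, by Lemma~\ref{lemma_first}. Suppose this is done for some $k$. Then (E) and (C) hold up to level $j_k$, and Lemma~\ref{lemma_step} excludes violations with highest level in $[j_{k+1},1.05j_k]$. Since $j_{k+2}\leq 1.05j_k$, this completes the step.

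In the limit we obtain a completion in which all cycles and all excursions from $\rt$ satisfy the required bounds. Property (E) for the other excursions follows by truncation.
\end{proof}

\section{Actions on products of two trees}\label{sect_products}

\begin{theorem}\label{thm_main}
Let $\Delta$ be a compact connected non-positively curved $\VH$ complex and let $\varepsilon>0$. There exist locally finite regular trees $T$, $T'$, a free factor-preserving action of $\pi_1(\Delta)$ on $T\times T'$, and an equivariant map $F$ from the vertices of $\widetilde{\Delta}$ to the vertices of $T\times T'$ such that
\[
(1-\varepsilon)\,d(u,v)\leq d(F(u),F(v))\leq d(u,v)\qquad\mbox{for all $u,v$.}
\]
\end{theorem}
\begin{proof}
Identify all vertices of $\Delta$, and attach one vertical and one horizontal loop. The new link is the disjoint union of the old links and four points, so the new complex is non-positively curved. Its fundamental group is the free product of $\pi_1(\Delta)$ and a free group. Its universal cover is assembled from copies of $\widetilde{\Delta}$ and edges, glued at vertices in a tree-like pattern, so $\widetilde{\Delta}$ embeds in it equivariantly and isometrically. We may therefore assume that $\Delta$ is as in Section~\ref{sect_complexes}.

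Choose an integer $m\geq 2$ with $1/m\leq\varepsilon$. Let $G=\pi_1(\Delta)$ act on $T$ by the completion given by Theorem~\ref{thm_completion}. Take $g\in G$ and a path $p$ as in Lemma~\ref{lemma_path}. The standard decomposition of $p$ consists of vertical edges, excursions, and $|g(\rt)|$ further ascending edges. By (E), each of these excursions $\delta$ has $|\delta|_X\leq|\delta|_S/m$. Hence
\[
|g|_X\leq|p|_X\leq|g(\rt)|+\frac{1}{m}|p|_S\leq|g(\rt)|+\frac{1}{m}|g|_S.
\]
The generators in $S$ fix $\rt$, and those in $X$ move it to a neighbor. So
\[
|g|_X-\frac{1}{m}|g|_S\leq d(\rt,g(\rt))\leq|g|_X.
\]
Now exchange the vertical and horizontal edges, that is, pass to the dual automaton. We get an action of $G$ on a locally finite regular tree $T'$ with a vertex $\rt'$ such that
\[
|g|_S-\frac{1}{m}|g|_X\leq d(\rt',g(\rt'))\leq|g|_S.
\]
Put $o=(\rt,\rt')\in T\times T'$. The sum of the two estimates is
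\[
\Bigl(1-\frac{1}{m}\Bigr)|g|\leq d(o,g(o))\leq|g|.
\]
Thus $F(g)=g(o)$ is the required map. If $g$ fixes a point of $T\times T'$, then the orbit of $o$ under $\langle g\rangle$ is bounded, so the lengths $|g^n|$ are bounded. Since $G$ is torsion-free, $g=1$. Hence the action is free.
\end{proof}

\begin{corollary}\label{cor_surface}
The fundamental group of a closed orientable surface of genus $g\geq 2$ acts freely on a product of two locally finite regular trees, and the orbit maps are quasi-isometric embeddings.
\end{corollary}
\begin{proof}
The surface is a $(g-1)$-sheeted cover of the complex in Example~\ref{ex_genus2}, so Theorem~\ref{thm_main} applies to it.
\end{proof}

\begin{corollary}\label{cor_fp}
Let $G$ be a finitely presented group with a free factor-preserving action on a product of two simplicial trees. Then $G$ has a free factor-preserving action on a product of two locally finite regular trees whose orbit maps are quasi-isometric embeddings.
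\end{corollary}
\begin{proof}
The quotient of the given product by $G$ is a non-positively curved $\VH$ complex $Z$ with $\pi_1(Z)=G$. Represent the generators of a finite presentation of $G$ by edge loops at a vertex. Choose a compact connected subcomplex $\Delta\subset Z$ that contains these loops and null-homotopies of the relators. We get homomorphisms $G\rightarrow\pi_1(\Delta)\rightarrow G$ whose composition is the identity. So $G$ is a retract of $\pi_1(\Delta)$, and in particular an undistorted subgroup. The links of $\Delta$ have no double edges, and it remains to restrict to $G$ the action given by Theorem~\ref{thm_main}.
\end{proof}

\begin{remark}
In Theorem~\ref{thm_main}, the quotient of $T\times T'$ by $\pi_1(\Delta)$ is aspherical. Hence every compact connected non-positively curved $\VH$ complex is homotopy equivalent to a complete $\VH$ complex with finite links, which is in general not compact.
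\end{remark}

\begin{remark}
The Salvetti complex of a finite bipartite graph is a non-positively curved $\VH$ complex. So the corresponding right-angled Artin group acts freely on a product of two locally finite trees.
\end{remark}

The transitions in Lemma~\ref{lemma_step} are chosen afresh at every level, and nothing makes the resulting automaton finite. The construction also uses the absence of relations among the vertical edges. For these reasons it leaves the following questions unanswered.

\begin{question}
Does a closed surface group of genus at least two embed in a cocompact lattice in a product of two locally finite trees?
\end{question}

\begin{question}
Does every finitely generated right-angled Artin group act freely on a finite product of locally finite trees?
\end{question}

\end{document}
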